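\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\A{\mathcal{A}}
\def\T{\mathcal{T}}
\def\X{\mathcal{X}}
\def\Y{\mathcal{Y}}
\def\HH{\widetilde H}
\def\rr{\mathbf{r}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\Prod}{Prod}
\newcommand*{\rMod}{\textrm{\textup{Mod-}}}
\newcommand{\FP}[1]{\textrm{\textup{FP}}_{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Cotilting torsion pairs and one-relator groups]{Cotilting torsion pairs, coherence, and group rings of one-relator groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

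\begin{abstract}
We prove that the group ring of a one-relator group over an arbitrary right noetherian ring is right coherent. In particular this holds over the integers and over fields of any characteristic. We first show that the coherence of such a ring is a weak form of the Reiten-Ringel condition for a cotilting torsion pair over a noetherian ring, and then verify this weak form by a length estimate. We also show that a ring with a $\Sigma$-pure injective $n$-cotilting module need not be coherent when $n\geq 2$, answering a question of Colpi, Mantese and Tonolo, and that a graded algebra with one relation need not be coherent, disproving a conjecture of Piontkovski.
\end{abstract}

\maketitle

\section*{Introduction}

A ring is right coherent when its finitely presented right modules form an abelian subcategory of the category of all modules. Outside the noetherian case this is seldom easy to check. Colpi, Mantese and Tonolo \cite{CMT} found that cotilting theory can provide the missing chain condition: a $\Sigma$-pure injective 1-cotilting module has a locally noetherian heart, and this forces the ring to be coherent. Over a noetherian ring they identified $\Sigma$-pure injectivity with a finiteness condition on the torsion pair, due to Reiten and Ringel \cite{RR}. They asked whether cotilting modules of higher injective dimension detect coherence as well.

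Here we use a finiteness condition of this kind to settle the coherence problem for a classical family of non-noetherian rings. Our main result (see Theorem~\ref{thm:main}) is that \emph{the group ring $SG$ is right coherent for every one-relator group $G$ and every right noetherian ring $S$}. For $S$ a field of characteristic zero this is a theorem of Jaikin-Zapirain and Linton \cite{JL}, obtained together with their proof of Baumslag's conjecture that one-relator groups are coherent. Their argument uses two ingredients: the Linnell division ring, which comes from the Atiyah conjecture in characteristic zero, and the fact that second syzygies over the group algebra are projective. The second ingredient is lost already for $S=\mathbb Z$. As far as we know, the theorem is new both for $\mathbb Z$ and for fields of positive characteristic.

Section~\ref{sec:pair} attaches to a finite aspherical $2$-complex a cotilting torsion pair over a noetherian ring. We show that the group ring of the fundamental group is coherent if and only if this pair satisfies a weak form of the Reiten-Ringel condition (see Proposition~\ref{prop:criterion}).

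Section~\ref{sec:count} contains the length estimates (see Lemma~\ref{lem:count} and Proposition~\ref{prop:key}). They are based on the stackings introduced by Louder and Wilton \cite{LW} to prove Wise's conjecture on $W$-cycles, which was proved independently by Helfer and Wise \cite{HW}. The idea of replacing the counting of edges in a stacking by increments of a submodular function appears in work of Shomroni \cite{Sh}. We need a version with an error term, which allows maps that are not injective.

In Section~\ref{sec:noeth} the error term lets us descend along the Krull filtration of the category of $S$-modules, and so prove the main theorem. It follows that torsion-free one-relator groups are regular coherent in the sense of Waldhausen (see Corollary~\ref{cor:regular}).

Section~\ref{sec:ex} is devoted to examples. The main theorem cannot be deduced from the criterion of \cite{CMT}, since some of our rings have no $\Sigma$-pure injective 1-cotilting module (see Proposition~\ref{prop:BS}). That criterion fails in every injective dimension $n\geq2$ (see Proposition~\ref{prop:problem}). Lastly, our theorem does not extend to one-relator monoids or to one-relator graded algebras (see Proposition~\ref{prop:monoid}).

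\section*{Notation and terminology}

Throughout, $S$ is a right noetherian ring, and modules are right modules unless stated otherwise. For cotilting modules, and for the classes $\FP n$ of $n$-presented modules, we follow \cite{CMT}. By Chase's theorem \cite{Ch}, a ring $R$ is right coherent if and only if every product $R^I$ is flat as a left module.

A Grothendieck category is \emph{locally finite} if each object is the sum of its subobjects of finite length. We write $\ell$ for the length. Formulas written with elements in such a category are to be read as definitions of morphisms. An object is \emph{coherent} if it is finitely presented and so are its finitely generated subobjects. In a locally finitely presented Grothendieck category the coherent objects are closed under kernels, cokernels and extensions \cite{He}.

For an ordinal $\alpha$, let $\T_\alpha$ and $\T_{<\alpha}$ be the classes of $S$-modules whose finitely generated submodules have Krull dimension $\leq\alpha$ and $<\alpha$, respectively. Put $\T_{-1}=0$. These are localizing subcategories, $\T_\alpha/\T_{<\alpha}$ is locally finite, and $\T_\alpha=\rMod S$ for large $\alpha$ \cite{GR}.

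By a \emph{complex} $Z$ we mean a finite connected $2$-complex whose faces are attached along non-empty closed edge paths. We denote by $\Gamma$ its $1$-skeleton, and put $F=\pi_1\Gamma$ and $G=\pi_1Z$. Each edge $e$ is oriented, from $s(e)$ to $t(e)$. The boundary circle of a face is divided into \emph{sides}, lying over edges, and \emph{corners}, lying over vertices. A side $\sigma$ inherits the orientation of its edge, so it runs from a corner $s(\sigma)$ to a corner $t(\sigma)$.

A \emph{stacking} of $Z$ consists of linear orders on the set of sides over each edge and on the set of corners over each vertex, such that $\sigma<\tau$ implies $s(\sigma)<s(\tau)$ and $t(\sigma)<t(\tau)$. It is \emph{good} if every face has a side which is minimal over its edge and a side which is maximal over its edge. We call $Z$ \emph{admissible} if it is aspherical, it has a good stacking, and $\Delta G$ embeds in a division ring for every division ring $\Delta$.

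The following statement collects all the known results on one-relator groups that we use.

\begin{theorem}\label{thm:known}
Every finitely generated one-relator group has a subgroup of finite index which is the fundamental group of an admissible complex.
\end{theorem}
\begin{proof}
Recall that the group ring of a bi-orderable group over a division ring embeds in the division ring of Malcev-Neumann series. Hence a graph is admissible, and we may assume that the relator is $w^n$, with $w\neq1$ cyclically reduced and not a proper power. By \cite{LW}, the complex obtained by attaching a face along $w$ to a bouquet of circles has a stacking. It is good, as there is only one face. If $n=1$, this complex is aspherical by Lyndon's Identity Theorem \cite{Ly}, and the embedding in a division ring is the theorem of Lewin and Lewin \cite{LL}.

If $n>1$, the group is virtually special \cite{Wi}. So it has a normal subgroup $G$ of finite index which embeds in a right-angled Artin group, and $G$ is bi-orderable \cite{DT}. Let $\Gamma$ be the corresponding finite cover of the bouquet. Since $G$ is torsion-free, the circle $w$ pulls back to a union of circles, each covering it $n$ times. Attach one face along each of them. The resulting complex has fundamental group $G$, and is aspherical by \cite{Ly}. The stacking pulls back to it, and stays good because each new circle maps onto the old one.
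\end{proof}

\section{A cotilting torsion pair attached to a complex}\label{sec:pair}

Let $Z$ be a complex and $\A$ a Grothendieck category. For each face $f$ we list the corners and the sides in the order in which they occur along the boundary:
\[c_0,\ \sigma_1,\ c_1,\ \dots,\ \sigma_n,\ c_n=c_0.\]
Let $v_f$ be the vertex under $c_0$, let $p_i$ be the path in $\Gamma$ traced by $\sigma_1,\dots,\sigma_i$, and put $w_f=p_n$. If $\sigma_i$ is traversed according to its orientation, put $\varepsilon_i=1$ and $q_i=p_{i-1}$. Otherwise put $\varepsilon_i=-1$ and $q_i=p_i$.

A \emph{local system} on $Z$, or on $\Gamma$, is a functor from the fundamental groupoid to $\A$. For $\A=\rMod S$ we identify local systems on $Z$ with $SG$-modules, and those on $\Gamma$ with $SF$-modules. A local system $N$ on $\Gamma$ has a largest quotient $\overline N$ which is a local system on $Z$. The kernel of $N\to\overline N$ is generated by the subobjects $(w_f-1)N_{v_f}$.

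A \emph{family} $V$ is a finite list of objects of $\A$, each based at a vertex. We use the same letter for their direct sum. Let $V[\Gamma]$ and $V[Z]=\overline{V[\Gamma]}$ be the local systems freely generated by $V$. Thus an object based at $v$ contributes, at a vertex $u$, one copy of itself for each homotopy class of paths from $v$ to $u$. For $\A=\rMod S$ we have $V[Z]\cong V\otimes_SSG$.

A \emph{diagram} $X$ consists of objects $X_v$, $X_e$, $X_f$, one for each cell of $Z$, and of the following morphisms:
\begin{itemize}
\item $s_e\colon X_e\to X_{s(e)}$ and $t_e\colon X_e\to X_{t(e)}$, for each edge $e$;
\item $\lambda_\sigma\colon X_f\to X_e$, for each side $\sigma$ of $f$ over $e$;
\item $\lambda_c\colon X_f\to X_v$, for each corner $c$ of $f$ over $v$.
\end{itemize}
We require $s_e\lambda_\sigma=\lambda_{s(\sigma)}$ and $t_e\lambda_\sigma=\lambda_{t(\sigma)}$. Let $X_0=(X_v)$, $X_1=(X_e)$ and $X_2=(X_f)$ be the corresponding families, based at the vertices $v$, $s(e)$ and $v_f$.

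A diagram has two chain complexes. The first is
\[X_2\xrightarrow{\ d\ }X_1\xrightarrow{\,t-s\,}X_0,\qquad d=\textstyle\sum_i\varepsilon_i\lambda_{\sigma_i}\ \text{ on }X_f.\]
Its homology is denoted by $H_i(Z;X)$. We write $H_1(\Gamma;X)$ and $H_0(\Gamma;X)$ for the kernel and the cokernel of $t-s$. The second is the complex of local systems
\[X[Z]\colon\qquad X_2[Z]\xrightarrow{\ \partial_2\ }X_1[Z]\xrightarrow{\ \partial_1\ }X_0[Z],\]
where, for $x\in X_e$ and $y\in X_f$,
\begin{equation}\label{eq:boundary}
\partial_1x=e^{-1}t_e(x)-s_e(x),\qquad \partial_2y=\textstyle\sum_i\varepsilon_i\,q_i^{-1}\lambda_{\sigma_i}(y).
\end{equation}
Its homology is denoted by $\HH_i(X)$. At each vertex, $X[Z]$ is the cellular chain complex of the universal cover of $Z$ with coefficients in the pullback of $X$. Both complexes are exact functors of $X$ and commute with direct limits.

Let $N$ be a local system on $\Gamma$, and let $T=(T_f)$ be a family of subobjects $T_f\leq N_{v_f}$ on which $w_f$ acts as the identity. We obtain a diagram $(N,T)$ with objects $N_v$, $N_{s(e)}$, $T_f$ by setting $s_e=1$, $t_e=e$, $\lambda_{c_i}=p_i$ and $\lambda_{\sigma_i}=q_i$. All its maps are monomorphisms. A local system $M$ on $Z$ is regarded as a diagram by taking $T_f=M_{v_f}$. If $Z$ is aspherical, then $M[Z]$ is a resolution of $M$, and $H_*(Z;V[Z])$ is $V$ concentrated in degree $0$. These two facts apply in particular to $\Gamma$ in place of $Z$.

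For the rest of this section let $\A=\rMod S$. Diagrams are then the modules over the algebra $\Lambda$ of a finite category with coefficients in $S$. This ring is right noetherian.

\begin{lemma}\label{lem:pair}
The class $\Y=\{Y\mid \HH_2(Y)=0\}$ is the torsion-free class of a cotilting torsion pair $(\X,\Y)$ in $\rMod\Lambda$.
\end{lemma}
\begin{proof}
The functor $\HH_2$ is left exact and commutes with direct limits, and $\HH_2(\prod Y_i)$ embeds in $\prod\HH_2(Y_i)$. So $\Y$ is a torsion-free class closed under direct limits. By \cite{BK} it remains to see that $\Lambda\in\Y$. A diagram freely generated at a vertex or at an edge has no $2$-chains. In the one freely generated at a face, $X_2=S$ and $X_1$ is free on the sides of that face. The component of $\partial_2$ at any one side is then an isomorphism.
\end{proof}

For a diagram $Y$, let $\rr(Y)$ be the subdiagram generated by the coefficients of all the cycles in $\HH_2(Y)\subseteq Y_2[Z]$. It is the smallest subdiagram with the same $\HH_2$ as $Y$. Every morphism from $\rr(Y)$ to a member of $\Y$ vanishes, and $\rr(Y)=0$ if and only if $Y\in\Y$. Thus $\rr(Y)$ is the first step in the transfinite construction of the torsion part of $Y$.

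By \cite[Theorem~4.3 and Proposition~4.4]{CMT}, the Reiten-Ringel condition for $(\X,\Y)$ says that the whole torsion part of $Y/X$ is finitely generated whenever $Y\in\Y$ and $X\leq Y$ is finitely generated. It holds if and only if the cotilting module is $\Sigma$-pure injective. Coherence needs only the first step, and only for local systems.

\begin{proposition}\label{prop:criterion}
Let $Z$ be aspherical. The following are equivalent:
\begin{enumerate}
\item $SG$ is right coherent;
\item $\rr(M/X)$ is finitely generated for every local system $M$ on $Z$ and every finitely generated subdiagram $X$ of $M$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $R=SG$. Since $M[Z]$ is a resolution, there is an isomorphism $\HH_2(M/X)\cong\HH_1(X)$, natural in $X$. Moreover $X[Z]$ is a complex of finitely presented $R$-modules.

$1\Rightarrow2$: the module $\HH_1(X)$ is finitely generated. The coefficients of a finite set of generators of $\HH_2(M/X)$ generate $\rr(M/X)$.

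$2\Rightarrow1$: given $X$, define a finitely generated subdiagram $X'$ by $X'/X=\rr(M/X)$. The map $\HH_2(M/X)\to\HH_2(M/X')$ is zero, hence so is $\HH_1(X)\to\HH_1(X')$.

The left module $R^I$ is flat over $S$, since $S$ is right noetherian. So $\Tor_i^R(V[Z],R^I)=\Tor_i^S(V,R^I)=0$ for $i>0$ and any family $V$, and $\Tor^R_*(M,R^I)$ can be computed from the resolution $M[Z]$. Letting $X$ run over the finitely generated subdiagrams of $M$, we get
\[\Tor_1^R(M,R^I)=\varinjlim H_1(X[Z]\otimes_RR^I)=\varinjlim\HH_1(X)^I=0.\]
Thus $R^I$ is flat, and Chase's theorem applies.
\end{proof}

\section{Length estimates}\label{sec:count}

In this section $Z$ is a complex with a good stacking and $\A$ is locally finite. We number the sides of each face so that $\sigma_1$ is minimal over its edge. For a diagram $X$ we put
\[D(X)=\bigoplus_f\Ker(\lambda_{\sigma_1}\colon X_f\to X_1),\qquad \delta(X)=\ell(D(X)).\]
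When $\A=\rMod\Delta$ for a division ring $\Delta$, and $Q$ is a division ring containing $\Delta G$, we also put $H_1^Q(X)=\Ker(\partial_1\otimes_{\Delta G}Q)$.

\begin{lemma}\label{lem:count}
If $X_2$ has finite length, then
\[\ell(X_2)\leq\ell(H_1(\Gamma;X))+\delta(X).\]
For $\A=\rMod\Delta$ we also have $\ell(X_2)\leq\dim_QH_1^Q(X)+\delta(X)$.
\end{lemma}
\begin{proof}
Write $h(X)$ for either $\ell(H_1(\Gamma;X))$ or $\dim_QH_1^Q(X)$. We argue by induction on $\ell(X_2)$. Neither $h$ nor $\delta$ increases on passing to a subdiagram, so we may assume that $X$ is generated by $X_2$.

Let $x$ be a side or a corner of a face $f$. Put
\[B_x=\sum_{y<x}\Img\lambda_y,\qquad \mu(x)=\ell\big((B_x+\Img\lambda_x)/B_x\big)=\ell\big(X_f/\lambda_x^{-1}(B_x)\big),\]
where $y$ runs over the sides, or corners, of all faces which lie over the same cell as $x$ and precede $x$.

Suppose first that $\mu(\sigma)>0$ for a side $\sigma$ of a face $f$ which is maximal over its edge $e$. Replacing $X_e$ by $B_\sigma$ and $X_f$ by $\lambda_\sigma^{-1}(B_\sigma)$ gives a subdiagram $X'$. The quotients $X_f/X'_f$ and $X_e/B_\sigma$ are isomorphic via $\lambda_\sigma$, and have length $\mu(\sigma)$. In the exact sequence
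\[0\to H_1(\Gamma;X')\to H_1(\Gamma;X)\to X_e/B_\sigma\]
the last map is onto, because its composite with $d\colon X_f\to H_1(\Gamma;X)$ is induced by $\pm\lambda_\sigma$. The same argument, with $\partial_2$ in place of $d$, applies to $H_1^Q$. Hence $h(X)=h(X')+\mu(\sigma)$ and $\ell(X_2)=\ell(X'_2)+\mu(\sigma)$, and we conclude by induction.

Suppose now that $\mu$ vanishes on all maximal sides. For a side $\sigma$ over $e$, the definition of a stacking gives $s_e(B_\sigma)\subseteq B_{s(\sigma)}$. So $\lambda_\sigma^{-1}(B_\sigma)\subseteq\lambda_{s(\sigma)}^{-1}(B_{s(\sigma)})$, and $\mu(s(\sigma))\leq\mu(\sigma)$. Likewise $\mu(t(\sigma))\leq\mu(\sigma)$. Fix a face $f$ and a maximal side $\sigma_j$ of it. Using $\mu(c_i)\leq\mu(\sigma_{i+1})$ for $i<j$ and $\mu(c_i)\leq\mu(\sigma_i)$ for $i\geq j$, we find
\[\sum_{i=1}^n\mu(\sigma_i)-\sum_{i=1}^n\mu(c_i)\ \geq\ \mu(\sigma_1)-\mu(\sigma_j)\ =\ \ell(X_f)-\ell(\Ker\lambda_{\sigma_1}).\]
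As $X$ is generated by $X_2$, the sum of $\mu$ over all sides is $\ell(X_1)$, and its sum over all corners is $\ell(X_0)$. Adding over the faces gives
\[h(X)\geq\ell(X_1)-\ell(X_0)\geq\ell(X_2)-\delta(X).\qedhere\]
\end{proof}

The next lemma lifts finitely many relations from $Z$ to $\Gamma$.

\begin{lemma}\label{lem:lift}
Let $U$ be a family of finite length, $\varphi\colon U[\Gamma]\to L$ a morphism of local systems on $\Gamma$, and $J$ a finitely generated subobject of the kernel of $\overline\varphi\colon U[Z]\to\overline L$. Then there exist:
\begin{enumerate}
\item a finitely generated subobject $K$ of $L$ containing $\Img\varphi$;
\item a family $T$ of finite length subobjects $T_f\leq(L/K)_{v_f}$ on which $w_f$ acts as the identity;
\item an epimorphism $\psi\colon U[Z]\oplus T[Z]\to\overline K$, whose composite with $\overline K\to\overline L$ is $(\overline\varphi,0)$, such that $\psi(J)\subseteq\psi(T[Z])$.
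\end{enumerate}
\end{lemma}
\begin{proof}
Choose a finitely generated $J_0\leq U[\Gamma]$ mapping onto $J$. Then $\varphi(J_0)$ is a finitely generated subobject of $\Ker(L\to\overline L)$. So there is a family $E$ of finite length subobjects $E_f\leq L_{v_f}$ such that $\varphi(J_0)$ lies in the image of the morphism $\eta\colon E[\Gamma]\to L$ given on $E_f$ by $w_f-1$.

Put $K=\Img\varphi+\Img\eta$, and let $T_f$ be the image of $E_f$ in $L/K$. Then (1) and (2) hold. The morphism $E[Z]\to\overline K$ induced by $\eta$ kills $E_f\cap K_{v_f}$, because $w_f$ acts trivially on $\overline K$. So it factors through $T[Z]$. Together with the morphism induced by $\varphi$, this gives $\psi$.
\end{proof}

Let $J\leq V[Z]$, and let $0=V^0\leq V^1\leq\dots\leq V^r=V$ be a chain of subfamilies. The \emph{layers} of $J$ with respect to this chain are the objects
\[(J\cap V^i[Z])/(J\cap V^{i-1}[Z])\ \leq\ (V^i/V^{i-1})[Z].\]
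The number of non-zero layers does not decrease if $J$ is enlarged or the chain is refined.

\begin{proposition}\label{prop:key}
Let $X$ be a diagram of finite length, and assume that $\HH_2(X)$ has $m$ non-zero layers with respect to some chain in $X_2$. Then there are a finitely generated $K\leq X_1[\Gamma]$, a family $V$ of finite length, and an exact sequence
\[0\to J'\to V[Z]\to\overline K\to0\]
such that $J'$ has at least $m$ non-zero layers with respect to a composition series of $V$, and
\[\ell(V)\leq\ell(H_0(\Gamma;K))+\delta(X).\]
\end{proposition}
\begin{proof}
Choose a finitely generated $J\leq\HH_2(X)$ with $m$ non-zero layers. Put $L=X_1[\Gamma]$. The second formula in \eqref{eq:boundary} defines a morphism $\varphi\colon X_2[\Gamma]\to L$ with $\overline\varphi=\partial_2$. Let $K$, $T$ and $\psi$ be given by Lemma~\ref{lem:lift}, and put $V=X_2\oplus T$ and $J'=\Ker\psi$. The projection of $J'$ to $X_2[Z]$ contains $J$. Adding $T$ to each term of the given chain and refining, we obtain a composition series of $V$ for which $J'$ has at least $m$ non-zero layers.

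To prove the inequality we construct a diagram $W$ with $W_2=V$. Put $N=L/K$, and let $u\colon X_e\to N_{s(e)}$ be the canonical maps. Set
\[W_v=X_v\oplus N_v,\qquad W_e=X_e\oplus N_{s(e)},\qquad W_f=X_f\oplus T_f,\]
\[s_e(x,z)=(s_ex,\ z),\qquad t_e(x,z)=(t_ex,\ e(z+ux)).\]
For $(y,z)\in W_f$ and $0\leq i\leq n$ put
\[z_i=p_i\Big(z+\sum_{j\leq i}\varepsilon_j\,q_j^{-1}u\lambda_{\sigma_j}(y)\Big).\]
Since $K$ contains $\Img\varphi$ and $w_f$ fixes $T_f$, we have $z_n=w_fz=z_0$. So we may define
\[\lambda_{c_i}(y,z)=(\lambda_{c_i}y,\ z_i),\qquad
\lambda_{\sigma_i}(y,z)=\begin{cases}(\lambda_{\sigma_i}y,\ z_{i-1})&\text{if }\varepsilon_i=1,\\ (\lambda_{\sigma_i}y,\ z_i)&\text{if }\varepsilon_i=-1.\end{cases}\]
Let $e$ be the edge under $\sigma_i$. If $\varepsilon_i=1$, then $z_i=e(z_{i-1}+u\lambda_{\sigma_i}y)$. If $\varepsilon_i=-1$, then $z_{i-1}=e(z_i+u\lambda_{\sigma_i}y)$. Hence $W$ is a diagram, and there is an exact sequence
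\[0\to(N,T)\to W\to X\to0.\]
The maps of $(N,T)$ are monomorphisms, so $\delta(W)\leq\delta(X)$.

Let $W'$ be the diagram on $\Gamma$ defined on vertices and edges like $W$, but with $L$ in place of $N$. On $\Gamma$ we have exact sequences
\[0\to L\to W'\to X\to0,\qquad 0\to K\to W'\to W\to0.\]
Now $H_1(\Gamma;L)=0$ and $H_0(\Gamma;L)=X_1$, and the connecting morphism $H_1(\Gamma;X)\to X_1$ of the first sequence is the inclusion. So $H_1(\Gamma;W')=0$. By the second sequence, $H_1(\Gamma;W)$ embeds in $H_0(\Gamma;K)$. Lemma~\ref{lem:count}, applied to $W$, gives the inequality.
\end{proof}

\section{Group rings over noetherian rings}\label{sec:noeth}

Fix an admissible complex $Z$. Call a locally finite Grothendieck category \emph{$Z$-bounded} if, for every diagram $X$ of finite length in it and every chain in $X_2$, the object $\HH_2(X)$ has at most $\delta(X)$ non-zero layers. In such a category $\delta(X)=0$ implies $\HH_2(X)=0$.

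We will show that every locally finite category is $Z$-bounded. Vector spaces are treated first, because the coherence of $\Delta G$ is needed in the general case. Recall that submodules of free $\Delta F$-modules are free \cite{Co}.

\begin{lemma}\label{lem:vect}
For every division ring $\Delta$, the category $\rMod\Delta$ is $Z$-bounded.
\end{lemma}
\begin{proof}
Take the exact sequence of Proposition~\ref{prop:key}. The $\Delta F$-module $K$ is free, of rank $b=\ell(H_0(\Gamma;K))$, so $\overline K$ is a free $\Delta G$-module of rank $b$. Let $Q$ be a division ring containing $\Delta G$. Choose $m$ elements of $J'$ representing non-zero elements of distinct layers. They are in triangular form with respect to a basis of $V$, so they are linearly independent in $V[Z]\otimes Q$. They also lie in the kernel of the surjection onto $\overline K\otimes Q$. Thus $m\leq\ell(V)-b\leq\delta(X)$.
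\end{proof}

\begin{proposition}\label{prop:descent}
Assume that the categories $\T_\alpha/\T_{<\alpha}$ associated with $S$ are all $Z$-bounded. Then:
\begin{enumerate}
\item if $Y$ is a diagram of $S$-modules with $D(Y)$ finitely generated, then $\rr(Y)$ is finitely generated;
\item $SG$ is right coherent.
\end{enumerate}
\end{proposition}
\begin{proof}
By the snake lemma, if $D(Y)$ and $X\leq Y$ are finitely generated, then so is $D(Y/X)$. For a local system $M$ we have $D(M)=0$. So (2) follows from (1) and Proposition~\ref{prop:criterion}.

We prove (1) for diagrams in $\T_\alpha$, by induction on $\alpha\geq-1$. The case $\alpha=-1$ is trivial. For $\alpha\geq0$, let $\pi_\alpha\colon\T_\alpha\to\T_\alpha/\T_{<\alpha}$ be the quotient functor. It is exact and preserves direct sums, so it commutes with $\HH_2$ and $D$.

For a finitely generated $X\leq Y$, the diagram $\pi_\alpha X$ has finite length, and $\delta(\pi_\alpha X)\leq\ell(\pi_\alpha D(Y))<\infty$. Also $\HH_2(X)=\HH_2(Y)\cap X_2[Z]$. By hypothesis, along any chain of such subdiagrams the object $\pi_\alpha\HH_2(X)$ increases strictly at most $\ell(\pi_\alpha D(Y))$ times. So we can choose $X$ with $\pi_\alpha\HH_2(X)=\pi_\alpha\HH_2(Y)$. The image of $\HH_2(Y)$ in $\HH_2(Y/X)$ then belongs to $\T_{<\alpha}$. It is therefore contained in $\HH_2(Y')$, where $Y'$ is the largest subdiagram of $Y/X$ with objects in $\T_{<\alpha}$.

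The module $D(Y')\leq D(Y/X)$ is finitely generated, so it has Krull dimension $\beta<\alpha$. We claim that the coefficients of every cycle $z$ in $\HH_2(Y')$ generate a subdiagram in $\T_\beta$. Let $X'$ be this subdiagram, and suppose that its Krull dimension $\gamma$ exceeds $\beta$. Some coefficient of $z$ generates an $S$-module of dimension $\gamma$, so $\pi_\gamma(zS)\neq0$ and $\HH_2(\pi_\gamma X')\neq0$. But $\delta(\pi_\gamma X')=0$, because $D(X')\leq D(Y')$. This contradicts the hypothesis, and proves the claim.

Thus $\rr(Y')=\rr(Y'')$, where $Y''$ is the largest subdiagram of $Y'$ with objects in $\T_\beta$. By induction it is finitely generated. Its preimage in $Y$ is finitely generated and contains $\rr(Y)$. Since $\Lambda$ is right noetherian, (1) follows.
\end{proof}

By Lemma~\ref{lem:vect} and Proposition~\ref{prop:descent}, \emph{the ring $\Delta G$ is right coherent for every division ring $\Delta$}.

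Now let $\A$ be any locally finite Grothendieck category. The local systems on $Z$ form a Grothendieck category, generated by the finitely presented objects $V[Z]$ with $V$ of finite length. Let $C$ be a simple object of $\A$, based at some vertex, and put $\Delta=\End C$. The direct sums of copies of $C$ form a subcategory of $\A$ which is closed under subobjects and quotients, and is equivalent to $\rMod\Delta$. Under this equivalence the subobjects of $C[Z]$ correspond to the right ideals of $\Delta G$. Hence $C[Z]$ is coherent. Taking extensions and cokernels, we see that every finitely presented local system on $Z$ is coherent. The same is true on $\Gamma$, which is admissible too.

In particular a finitely presented local system $M$ on $Z$ has a resolution by objects $V[Z]$ with $V$ of finite length. So each $H_i(Z;M)$ has finite length, and we may put
\[\chi(M)=\sum_{i=0}^2(-1)^i\,\ell(H_i(Z;M)).\]
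This function is additive on exact sequences, and $\chi(V[Z])=\ell(V)$.

\begin{lemma}\label{lem:positive}
Let $C$ be a simple object and $I$ a non-zero finitely generated subobject of $C[Z]$. Then $\chi(I)\geq1$.
\end{lemma}
\begin{proof}
We may assume that $\A=\rMod\Delta$ and $C=\Delta$. Put $L=C[\Gamma]$, and choose $\varphi\colon U[\Gamma]\to L$ with $U$ of finite length and $\Img\overline\varphi=I$. By coherence we can apply Lemma~\ref{lem:lift} with $J=\Ker\overline\varphi$. This yields an exact sequence of finitely presented modules
\[0\to P\to T[Z]\to\overline K\to I\to0.\]
Here $K$ and $\overline K$ are free, of some rank $b$, over $\Delta F$ and $\Delta G$ respectively. The module $P$ is a third syzygy of $C[Z]/I$. So $H_i(Z;P)=0$ for $i>0$, and $\chi(P)\geq0$. Hence $\chi(I)\geq b-\ell(T)$.

Let $Q$ be a division ring containing $\Delta G$, and consider the diagram $X=(L/K,T)$. The map $X_1[\Gamma]\to X_0[\Gamma]$ is a free resolution of $L/K$, so
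\[H_1^Q(X)=\Tor_1^{\Delta F}(L/K,Q)=\Ker(K\otimes_{\Delta F}Q\to L\otimes_{\Delta F}Q).\]
Since $I\neq0$, this space has dimension $b-1$. As $\delta(X)=0$, Lemma~\ref{lem:count} gives $\ell(T)\leq b-1$.
\end{proof}

\begin{theorem}\label{thm:complex}
Let $Z$ be an admissible complex with fundamental group $G$. Then every locally finite Grothendieck category is $Z$-bounded, and $SG$ is right coherent for every right noetherian ring $S$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:descent} it is enough to prove the first assertion. Take the exact sequence of Proposition~\ref{prop:key}. The object $K$ is finitely presented, being a finitely generated subobject of $X_1[\Gamma]$. Hence $\overline K$, $J'$ and the layers of $J'$ are coherent. Lemma~\ref{lem:positive} gives
\[m\leq\chi(J')=\ell(V)-\chi(\overline K).\]
It remains to show that $\chi(\overline K)\geq\ell(H_0(\Gamma;K))$, for then $m\leq\delta(X)$.

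Let $K'$ be the kernel of $K\to\overline K$. Since $H_1(\Gamma;K)\leq H_1(\Gamma;X_1[\Gamma])=0$, we have an exact sequence
\[0\to H_1(\Gamma;\overline K)\xrightarrow{\ \kappa\ }H_0(\Gamma;K')\to H_0(\Gamma;K)\to H_0(\Gamma;\overline K)\to0.\]
For $y\in K_{v_f}$, with image $\overline y$ in $\overline K$, the element $\kappa(d\overline y)$ is the class of $(w_f-1)y$. The subobjects $(w_f-1)K_{v_f}$ generate $K'$, so $\kappa d$ is onto. Therefore $H_1(Z;\overline K)=0$ and $H_0(Z;\overline K)\cong H_0(\Gamma;K)$, which gives the required inequality.
\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ be a one-relator group and $S$ a right noetherian ring. Then $SG$ is right coherent. In particular $\mathbb ZG$ is coherent, and so is $kG$ for every field $k$.
\end{theorem}
\begin{proof}
Assume first that $G$ is finitely generated. By Theorems~\ref{thm:known} and~\ref{thm:complex}, $SG_0$ is right coherent for a subgroup $G_0$ of finite index. A homomorphism $(SG)^n\to SG$ is a map between finitely generated free $SG_0$-modules, so its kernel is finitely generated.

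In general $G$ is the directed union of finitely generated one-relator subgroups $G_i$, and $SG$ is free over each $SG_i$. So every finitely generated right ideal of $SG$ is induced from one of some $SG_i$, and is finitely presented.
\end{proof}

Following Waldhausen \cite{Wa}, a right coherent ring is \emph{regular} if its finitely presented modules have finite projective dimension. A group is \emph{regular coherent} if its group ring over every regular noetherian ring is regular coherent.

\begin{corollary}\label{cor:regular}
Torsion-free one-relator groups are regular coherent.
\end{corollary}
\begin{proof}
As above we may assume that the group is finitely generated. It is then the fundamental group $G$ of an admissible complex $Z$. Let $S$ be regular and $M$ a finitely presented $SG$-module. By Theorem~\ref{thm:main}, $M$ has a resolution $P$ by finitely generated projective modules. A quasi-isomorphism $P\to M[Z]$ factors through $X[Z]$ for some finitely generated subdiagram $X$ of $M$. So $M$ is a direct summand of $X[Z]$ in the derived category. The terms $X_i\otimes_SSG$ of this complex have finite projective dimension, hence so does $M$.
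\end{proof}

\begin{problem}
Does the conclusion of Theorem~\ref{thm:main} hold for the fundamental group of every finite $2$-complex with non-positive immersions?
\end{problem}

\section{$\Sigma$-pure injective cotilting modules and coherence}\label{sec:ex}

A ring with a $\Sigma$-pure injective 1-cotilting right module is right coherent \cite[Corollary~3.4]{CMT}. We first show that this criterion does not apply to all the rings of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:BS}
Let $G=\langle a,b\mid bab^{-1}=a^2\rangle$ and let $k$ be a field. The coherent ring $kG$ has no $\Sigma$-pure injective 1-cotilting module.
\end{proposition}
\begin{proof}
Suppose that it has one. By \cite[Theorem~3.3]{CMT} and its proof, the associated heart contains a noetherian object $V$ with $\End V\cong kG$. Let $I\leq V$ be the image of $a-1$. Since $b(a-1)=(a+1)(a-1)b$, we have $bI=(a+1)I\leq I$. The chain $I\leq b^{-1}I\leq b^{-2}I\leq\cdots$ is stationary, so $bI=I$. Thus $a+1$ restricts to an epimorphism of the noetherian object $I$ onto itself, which must be an automorphism. It follows that $a-1\in(a+1)^2kG$. Projecting onto $k[a,a^{-1}]$, we find that $(a+1)^2$ divides $a-1$ in that ring, which is false.
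\end{proof}

Next we answer \cite[Problem~3.5]{CMT} in the negative. The example also shows that the index $n$ in the equality $\FP n=\FP{n+1}$ of \cite[Theorem~2.2]{CMT} cannot be lowered.

\begin{proposition}\label{prop:problem}
For each $n\geq2$ there is a ring $R$ such that $R_R$ is a $\Sigma$-pure injective $n$-cotilting module and $\FP{n-1}\neq\FP n$. In particular $R$ is not right coherent.
\end{proposition}
\begin{proof}
Let $k\subseteq K$ be a field extension of infinite degree, and let $e_0,\dots,e_n$ be the primitive idempotents of $K^n\times k$, in this order. Let $N=\bigoplus_{i<n}e_iNe_{i+1}$ be the bimodule with $e_iNe_{i+1}=K$ for each $i<n$, and let $R=(K^n\times k)\oplus N$ be the trivial extension.

Denote by $C_i$ the simple top of $e_iR$. The radical of $e_iR$ is $C_{i+1}$ for $i<n-1$. For $i=n-1$ it is an infinite direct sum of copies of $C_n=e_nR$. So the semiprimary ring $R$ has global dimension $n$, and $C_0$ belongs to $\FP{n-1}$ but not to $\FP n$.

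On the other hand $R$ is left artinian. Hence $R_R$ has finite length over its endomorphism ring and is $\Sigma$-pure injective. In particular each $R^{(I)}$ is a direct summand of $R^I$. Moreover $R^I$ is projective by \cite{Ch}. Thus $\Prod R$ is the class of projective modules, and $\Ext^i_R(R^I,R)=0$ for $i>0$. The other two conditions for an $n$-cotilting module hold because the global dimension is $n$.
\end{proof}

Piontkovski \cite{P} conjectured, by analogy with groups, that every graded algebra with a single defining relation is graded coherent, and proved this for quadratic relations. The following algebra is a counterexample. It is also the algebra of a one-relator monoid.

\begin{proposition}\label{prop:monoid}
Let $k$ be a field and $R=k\langle x,y\rangle/(x^2y^2-xyx^2)$. The right ideal $x^2R$ is not finitely presented.
\end{proposition}
\begin{proof}
The monoid $B=\langle x,y\mid x^2y^2=xyx^2\rangle$ is a basis of $R$. The words equal to $x^2y^m$ in $B$ are the words $(xy)^ix^2y^{m-2i}$ with $0\leq 2i\leq m$. Indeed each of these contains $x^2$ only once, so applying the relation to it can only change $i$ by one. Among them only $x^2y^m$ begins with $x^2$. Hence
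\begin{equation}\label{eq:cancel}
x^2v=x^2y^m\ \text{ implies }\ v=y^m\qquad(v\in B).
\end{equation}

The right annihilator $A$ of $x^2$ is spanned by the differences $u-v$ of distinct elements of $B$ with $x^2u=x^2v$. Suppose that $A$ is generated by finitely many of these, with all $u$ and $v$ of length at most $2j$. The element $z=y^{2j}xy^2$ is represented by only one word, so its left divisors of length at most $2j$ are powers of $y$. By \eqref{eq:cancel}, no power of $y$ occurs in the chosen generators. So $z$ has coefficient zero in every element of $A$. However
\[x^2(z-y^{2j+1}x^2)=(xy)^jx^2(xy^2-yx^2)=(xy)^jx\,(x^2y^2-xyx^2)=0,\]
a contradiction.
\end{proof}

\begin{remark}
In Theorem~\ref{thm:main} it is not enough to assume that $S$ is coherent. If $G$ is free of rank two, then $S=kG$ is coherent. But $SG=k[G\times G]$ is not, since the kernel of the homomorphism $G\times G\to\mathbb Z$ sending the four generators to $1$ is finitely generated and is not of type $\FP2$ over $k$.
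\end{remark}

\end{document}
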